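\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[A Verlinde formula for Brill--Noether loci]{A Verlinde formula for rank two Brill--Noether loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fMs}{\mathfrak{M}^{ss}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fH}{\mathfrak{H}}
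\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\begin{abstract}
Let $B_k$ be the locus of semistable rank two bundles with canonical determinant and at least $k$ sections on a general curve of genus $g\geq 4$.
Whenever its expected dimension is nonnegative, we determine the dimension of every cohomology group of every power of the theta bundle on $B_k$.
The answer is an alternating sum of Schur coefficients of deformed Verlinde sums.
The proof filters the structure sheaf of a Lagrangian degeneracy locus by Schur functors, and sums the terms of the filtration by a vertex operator calculation.
As applications, we compute the dimension of the linear span of $B_k$ in the space of $2\theta$-divisors, and the geometric genus of $B_k$.
\end{abstract}

\maketitle

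\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$ with canonical bundle $K$.
Let $M$ be the moduli space of semistable rank two bundles on $C$ with determinant $K$, and $\Theta$ the ample generator of its Picard group.
In 1988, Verlinde~\cite{Ver} predicted the formula
\begin{equation}\label{eq:verlinde}
h^0(M,\Theta^l)=\sum_{\nu=1}^{l+1}\left(\frac{l+2}{2\sin^2\frac{\pi\nu}{l+2}}\right)^{g-1}\qquad (l\geq 0),
\end{equation}
which now has several proofs; see for example \cite{BL,Tha}.

In the 1990s, Mukai~\cite{Muk1,Muk2} and Bertram--Feinberg~\cite{BF} began the study of the \textit{Brill--Noether loci}
\[
B_k=\{[E]\in M\,|\,E\mbox{ semistable},\ h^0(C,E)\geq k\},
\]
which we give the reduced structure.
Their expected dimension is
\[
\rho=3g-3-\tbinom{k+1}{2}.
\]
In low genus they are classical varieties.
For $(g,k)=(4,3)$ and $(5,4)$ one finds a cubic threefold and a Veronese surface~\cite{OPP}.
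For $(7,5)$, $(9,6)$ and $(11,7)$ one finds a Fano threefold of degree $12$, a quartic threefold and a K3 surface~\cite{Muk1,Muk2}.

The purpose of this paper is to extend \eqref{eq:verlinde} from $M$ to all the loci $B_k$.
The Euler characteristics of Brill--Noether loci of line bundles were computed by Anderson--Chen--Tarasca~\cite{ACT} and Chan--Pflueger~\cite{CP}.
In rank two, the general calculations that we know of concern the fundamental class~\cite{Muk2,LNP}.
They have been used to prove cases of existence~\cite{LNP} and to study the finite loci in genus $13$ and $16$~\cite{FJP,FV}.
To our knowledge, neither the Hilbert function nor the Hilbert polynomial of $B_k$ has been determined for general $g$ and $k$.

The property of a general curve on which we build is the following.

\begin{theorem}[Teixidor i Bigas~\cite{Tei2}]\label{thm:petri}
On a general curve, the Petri map $S^2H^0(E)\to H^0(S^2E)$ is injective for every semistable rank two bundle $E$ with determinant $K$.
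\end{theorem}

Our formula is written in terms of a deformation of the sum \eqref{eq:verlinde}.
Let $y=(y_1,\dots,y_r)$ be variables and $l\geq 0$.
For $1\leq\nu\leq l+1$, let $t_\nu\in\CC[[y]]$ be the solution of
\begin{equation}\label{eq:bethe}
t^{2l+4}\prod_{a=1}^r\frac{1-y_a/t}{1-y_at}=1
\end{equation}
with constant term $e^{\pi i\nu/(l+2)}$.
Put
\begin{equation}\label{eq:V}
V_{g,l}(y)=\sum_{\nu=1}^{l+1}\eta(t_\nu)^{g-1},\qquad
\eta(t)=\frac{2l+4+\sum_{a}\left(\frac{y_at}{1-y_at}+\frac{y_a}{t-y_a}\right)}{2-t^2-t^{-2}}.
\end{equation}
This is a symmetric power series whose constant term is \eqref{eq:verlinde}.
For $w,r\geq 0$, we define $N_g(l;w,r)$ to be the coefficient of the rectangular Schur polynomial $s_{(w^r)}(y)$ in
\begin{equation}\label{eq:N}
V_{g,l}(y_1,\dots,y_r)\prod_{a,b=1}^r\frac{1}{1-y_ay_b}.
\end{equation}
The main theorem (Theorem \ref{thm:main}) says that, on a general curve with $g\geq4$ and $\rho>0$,
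\begin{equation}\label{eq:intro}
h^0(B_k,\Theta^m)=\sum_{0\leq j\leq \min(m,\frac{k+1}{2})}(-1)^jN_g(m-j;\,2j,\,k+1-2j)
\end{equation}
for every integer $m$.
A companion formula gives the top cohomology, and the other groups vanish.
When $\rho=0$, the two formulas together count the points of $B_k$.

The proof has ingredients from several earlier works.
The $K$-theory class of a Lagrangian degeneracy locus is a $K$-theoretic $Q$-function of Ikeda--Naruse~\cite{IN}, for which Pfaffian formulas are known~\cite{HIMN,And}.
To separate the cohomology groups we need a statement about the structure sheaf itself.
Our filtration is modeled on the linear strands of the resolution of symmetric determinantal varieties by J\'ozefiak--Pragacz--Weyman~\cite{JPW}.
It is constructed with a tower of projective bundles of Kempf--Laksov type, and the version of Bott's theorem for complexes that appears in each step is close to results of Jiang~\cite{Jia}.
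On the moduli stack we use Teleman's vanishing theorem and his treatment of unstable strata~\cite{Tel1,Tel2}, together with the Hecke reflections and the index formula of Teleman--Woodward~\cite{TW}.
Related vanishing theorems for tensor powers of the universal bundle were proved by Tevelev--Torres~\cite{TT}.

The paper has two parts.
Sections \ref{sec:lag}--\ref{sec:operator} are about Lagrangian degeneracy loci.
Section \ref{sec:lag} presents $B_k$ as such a locus, Section \ref{sec:filtration} constructs the filtration, and Section \ref{sec:operator} sums its terms.
Sections \ref{sec:cohomology}--\ref{sec:examples} are about theta functions.
Section \ref{sec:cohomology} computes the cohomology of each term, Section \ref{sec:main} proves the main theorem, and Section \ref{sec:examples} evaluates the formula.

\section{Brill--Noether loci as Lagrangian degeneracy loci}\label{sec:lag}

\subsection{Review of the moduli stack}

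From now on, $C$ is a general curve of genus $g\geq4$, and $k\geq1$ satisfies $\rho\geq0$.
Let $\fM$ be the stack of rank two bundles $E$ with an isomorphism $\det E\cong K$, and $\fMs$ its semistable part.
The choice of a theta characteristic identifies $\fM$ with the stack of $SL_2$-bundles.
Let $\cE$ be the universal bundle on $C\times\fM$, and put
\[
F=R\pr_*\cE,\qquad G=F[1],\qquad \Theta=\det G.
\]
Serre duality gives $G\cong F^\vee$.
The canonical bundle of $\fM$ is $\Theta^{-4}$, and $\Theta$ descends to the line bundle on $M$ with the same name.
Direct image along $\fMs\to M$ is exact and preserves coherence, since it is given by taking invariants of a reductive group.

We will need two numerical facts.
First, $\rho\neq1$, because $\binom{k+1}{2}\not\equiv2 \pmod 3$.
Second,
\begin{equation}\label{eq:window}
2j(k+1-2j)<2g-2\qquad\mbox{for all } j\in\ZZ.
\end{equation}
Indeed, the left hand side is at most $(k+1)^2/4$.
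This is at most $4$ for $k\leq3$, and is less than $k(k+1)/3\leq 2g-2$ for $k\geq4$.

\subsection{Lagrangian pairs}

A \textit{Lagrangian pair} on a smooth stack $X$ of finite type consists of a symplectic vector bundle $W$ of rank $2n$ and Lagrangian subbundles $L_1,L_2\subset W$.
We attach to it the complex
\[
G=[L_2\to W/L_1\cong L_1^\vee]
\]
in degrees $-1,0$, and the line bundle $\Theta=\det G$.
Let $Z_k\subset X$ be the closed substack defined by the minors of size $n-k+1$ of this map.

Locally on a smooth atlas, we may choose a Lagrangian complement to both $L_1$ and $L_2$.
Then $W=N\oplus N^\vee$ with $L_2=N$ trivial, and $L_1$ is the graph of a symmetric form $A$ on $N$.
We call the pair \textit{versal} if, at each point $x$ of the atlas, the derivative of $A$ maps the tangent space onto $S^2(\ker A(x))^\vee$.
This space is the normal space to the $GL(N)$-orbit of $A(x)$.
Hence versality means that $(x,\gamma)\mapsto\gamma^tA(x)\gamma$ is a smooth map to $S^2N^\vee$.
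In other words, a versal pair is smooth-locally the pullback, along a smooth map, of the universal pair on $S^2N^\vee$.

Let $\pi:X'\to X$ parametrize the lines $S\subset L_1\cap L_2$, and put $\OO(1)=S^\vee$.
The stack $X'$ carries the Lagrangian pair $L_1/S,\,L_2/S\subset S^\perp/S$.
Repeating this construction $k$ times gives the stack $\pi_k:X^{(k)}\to X$ of flags $S_1\subset\dots\subset S_k\subset L_1\cap L_2$.
We assume $n\geq k$.

\begin{lemma}\label{lem:tower}
Suppose that the pair on $X$ is versal.
\begin{enumerate}
\item In the bundle $\PP(L_1)$ of lines in $L_1$, the stack $X'$ is the zero locus of a regular section of $L_2^\vee(1)$. It is smooth, and its pair is versal.
\item $Z_k$ is reduced of pure codimension $\binom{k+1}{2}$ or empty, and $R\pi_{k*}\OO=\OO_{Z_k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat the universal pair.
There $X'$ is the total space of the bundle $S^2(N/S)^\vee$ on $\PP(N)$, which has codimension $n$ in $S^2N^\vee\times\PP(N)$.
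Its pair is given by the tautological form on $N/S$.
This proves (1).
Similarly, $X^{(k)}$ is a flag bundle over the total space of $S^2(N/S_k)^\vee$ on the Grassmannian.
The latter is the standard desingularization of the variety of symmetric forms of corank at least $k$.
That variety has rational singularities, and its ideal is generated by the minors~\cite[\S6.3]{Wey}.
This proves (2).
\end{proof}

\subsection{Mukai's pair}

We recall the construction of \cite{Muk1,Muk2}.
Choose an effective divisor $D$ on $C$ of degree at least $\max(g,k)$.
On $\fMs$, put
\[
W=\pr_*\bigl(\cE(D)/\cE(-D)\bigr),\qquad L_1=\pr_*\cE(D),\qquad L_2=\pr_*\bigl(\cE/\cE(-D)\bigr).
\]
The determinant and the sum of residues give a symplectic form on $W$, for which $L_1$ and $L_2$ are Lagrangian.
We have $F\cong[L_1\to W/L_2]$, so the complex attached to this pair is $F^\vee\cong G$.
At a bundle $E$, the derivative in the definition of versality is the cup product $H^1(\mathrm{End}_0E)\to S^2H^0(E)^\vee$.
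This is the transpose of the Petri map, so the pair is versal by Theorem \ref{thm:petri}.

The reduced stack $Z_k$ has image $B_k$, and the direct image of $\OO_{Z_k}$ is $\OO_{B_k}$.
Therefore
\begin{equation}\label{eq:stack}
R\Gamma(B_k,\Theta^m)=R\Gamma(\fMs,\Theta^m\otimes\OO_{Z_k}).
\end{equation}

\begin{lemma}\label{lem:dim}
We have $\dim B_k\leq\rho$.
\end{lemma}
\begin{proof}
For the stable part, this is Lemma \ref{lem:tower}.
A strictly semistable point of $B_k$ is of the form $[L\oplus KL^{-1}]$ with $\deg L=g-1$ and $h^0(L)\geq k/2$.
By the Brill--Noether theorem, such $L$ depend on at most $g-\lceil k/2\rceil^2$ parameters.
So we need $\binom{k+1}{2}-\lceil k/2\rceil^2\leq 2g-3$.
This is clear for $k\leq3$.
It holds for $k=4$ because then $g\geq5$, and for $k\geq5$ it follows from $2g-2\geq k(k+1)/3$.
\end{proof}

\section{A filtration of the structure sheaf}\label{sec:filtration}

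In this section $X$ is any smooth stack with a versal pair.
We say that an object $\cA$ of a derived category is \textit{built from} a finite list of objects if there are maps $0=\cA_0\to\cA_1\to\dots\to\cA_e=\cA$ whose cones are the members of the list, in some order.

For a partition $\mu$, the Schur functor $\Sch_\mu$ of a bounded complex of vector bundles is the direct summand of its $|\mu|$-th tensor power cut out by a Young symmetrizer.
In characteristic zero, $\Sch_\mu$ preserves quasi-isomorphisms.
A short exact sequence of such complexes gives the usual Littlewood--Richardson filtration of $\Sch_\mu$ of the middle term.

\subsection{One step of the tower}

On $X'$, let $G'$ and $\Theta'$ be attached to the new pair, and put $G^\circ=[L_2\to(L_1/S)^\vee]$ in degrees $-1,0$.
We have
\begin{equation}\label{eq:models}
G^\circ\simeq[L_2\to L_1^\vee\to\OO(1)],\quad
G'\simeq[\OO(-1)\to L_2\to(L_1/S)^\vee],\quad
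\Theta'=\Theta(-2),
\end{equation}
where $L_2$ is in degree $-1$ in both complexes.
The second complex is an extension of $\OO(-1)[2]$ by $G^\circ$.
Hence $\Sch_\mu(G')$ is built from the objects
\begin{equation}\label{eq:strip}
\Sch_\nu(G^\circ)(-q)[2q],\qquad \mu/\nu\mbox{ a horizontal strip with $q\geq0$ boxes}.
\end{equation}

\begin{lemma}\label{lem:bott}
The cone of $\OO_X\to R\pi_*\OO_{X'}$ is $\Theta^{-1}[1]$.
More generally, for $a\geq0$ and a partition $\nu$, the complex $R\pi_*(\Sch_\nu(G^\circ)(a))$ is built from the following objects:
\begin{enumerate}
\item[(a)] $\Sch_\lambda(G)[-\ell]$, if there is a (necessarily unique) $\ell\geq0$ for which
\[
\lambda=(\nu_1-1,\dots,\nu_\ell-1,\,a+\ell,\,\nu_{\ell+1},\nu_{\ell+2},\dots)
\]
is weakly decreasing;
\item[(b)] $\Theta^{-1}\otimes\Sch_\nu(G)[1]$, if $a=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $b\geq0$, the chain map $\pi^*G\to\OO(1)$ induces
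\begin{equation}\label{eq:serre}
\Sym^bG\to R\pi_*\OO(b).
\end{equation}
By Lemma \ref{lem:tower}, the sheaf $\OO_{X'}(b)$ has a Koszul resolution on $\PP(L_1)$ with terms $\Lambda^iL_2\otimes\OO(b-i)$, $0\leq i\leq n$.
The terms with $i\leq b$ push forward to the terms of $\Sym^bG$, and those with $-n<b-i<0$ push forward to zero.
The only other term occurs for $b=0$ and $i=n$, and it contributes $\det L_2\otimes\det L_1[1]=\Theta^{-1}[1]$.
So \eqref{eq:serre} is an isomorphism for $b>0$, and has cone $\Theta^{-1}[1]$ for $b=0$.

For a vector space $U$, let $R=\Sym U$, and consider the complex $U\otimes R\to R(1)$ of graded $R$-modules in cohomological degrees $0,1$.
Apply $\Sch_\nu$ over $R$ and take the graded piece of degree $a$.
The result is a complex $T(U)$ of polynomial functors of $U$, with terms
\[
T^p(U)=\Sch_{\nu/(1^p)}(U)\otimes\Sym^{a+p}U.
\]
Since $a\geq0$, it computes the cohomology of $\Sch_\nu(\Omega^1(1))(a)$ on $\operatorname{Proj}R$.
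By Bott's theorem~\cite[Chapter 4]{Wey} for $\dim U$ large, this cohomology is $\Sch_\lambda(U)[-\ell]$ in case (a), and is zero if no such $\ell$ exists.
The category of polynomial functors is semisimple, so $T$ is homotopy equivalent to its cohomology.
This homotopy equivalence can be evaluated on the complex $G$.
Thus the total complex $T(G)$ is isomorphic to the object (a), or to zero.

The algebra map $\pi^*\Sym G\to\bigoplus_b\OO(b)$ and the first model in \eqref{eq:models} give a map
\[
T(G)\to R\pi_*(\Sch_\nu(G^\circ)(a)).
\]
It respects the filtrations by $p$.
On the $p$-th graded piece, it is \eqref{eq:serre} for $b=a+p$, tensored with $\Sch_{\nu/(1^p)}(G)[-p]$.
Its cone is therefore zero for $a>0$, and is the object (b) for $a=0$.
\end{proof}

\subsection{The filtration}

\begin{proposition}\label{prop:filtration}
The cone of $\OO_X\to\OO_{Z_k}$ is built from a list, depending only on $k$, of objects $\Theta^{-j}\otimes\Sch_\mu(G)[c]$ with
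\begin{equation}\label{eq:bounds}
1\leq j\leq\tfrac{k+1}{2},\quad
\mu\subset\bigl((2j)^{k+1-2j}\bigr),\quad
|\mu|\mbox{ even},\quad
1\leq c\leq\tbinom{k+1}{2}-|\mu|.
\end{equation}
\end{proposition}
\begin{proof}
We use $\OO_{Z_k}=R\pi_{k*}\OO$ and induction on $k$, starting with the empty list for $k=0$.
We have $X^{(k+1)}=(X')^{(k)}$.
Hence the cone for $k+1$ on $X$ is an extension of $\Theta^{-1}[1]$, which satisfies \eqref{eq:bounds}, and of $R\pi_*$ of the cone for $k$ on $X'$.

Take a member $\Theta'^{-j}\otimes\Sch_\mu(G')[c]$ of the list on $X'$.
By \eqref{eq:models} and \eqref{eq:strip}, it is built from the objects
\[
\Theta^{-j}\otimes\Sch_\nu(G^\circ)(2j-q)[c+2q],\qquad 0\leq q\leq\mu_1\leq2j.
\]
We apply Lemma \ref{lem:bott} with $a=2j-q$, and check \eqref{eq:bounds} for $k+1$.

Case (a) gives $\Theta^{-j}\otimes\Sch_\lambda(G)[c']$ with $c'=c+2q-\ell$.
If $\ell\geq1$, then $2j-q+\ell\leq\nu_\ell-1<2j$, so $\ell<q$.
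Thus $c'\geq c$ in all cases.
The partition $\lambda$ has at most $2j$ columns and at most one more row than $\nu$.
Its size $|\mu|+2j-2q$ is even, and
\[
c'+|\lambda|=c+|\mu|+2j-\ell\leq\tbinom{k+1}{2}+k+1.
\]

Case (b) occurs when $q=2j$, and gives $\Theta^{-j-1}\otimes\Sch_\nu(G)[c']$ with $c'=c+4j+1$.
Here $\mu$ is nonempty, so $2j\leq k$.
The strip $\mu/\nu$ meets every column of $\mu$, so $\nu$ has at most $k-2j=(k+2)-2(j+1)$ rows.
Finally, $|\nu|=|\mu|-2j$ is even, and
\[
c'+|\nu|=c+|\mu|+2j+1\leq\tbinom{k+1}{2}+k+1.\qedhere
\]
\end{proof}

\section{Operator calculation of the $K$-theory class}\label{sec:operator}

Let $\Lambda=\mathbb{Q}[p_1,p_2,\dots]$ be the ring of symmetric functions, with the notation of \cite[Chapter I]{Mac}.
Put $f_{k,0}=1$.
For $j\geq1$, put
\[
f_{k,j}=\sum(-1)^cs_\mu\in\Lambda,
\]
where the sum runs over the members with exponent $j$ of the list constructed in Proposition \ref{prop:filtration}.
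Then $[\OO_{Z_k}]=\sum_j\Theta^{-j}f_{k,j}(G)$ in $K$-theory.
The list is long, but these sums are simple.
Define the heat operator
\[
\Delta=\sum_{n\geq1}n\frac{\partial^2}{\partial p_n^2}.
\]

\begin{proposition}\label{prop:class}
For $0\leq j\leq\frac{k+1}{2}$, we have $f_{k,j}=(-1)^je^{\Delta}s_{((2j)^{k+1-2j})}$.
\end{proposition}

For example, $[\OO_{Z_1}]=1-\Theta^{-1}$ and $[\OO_{Z_2}]=1-\Theta^{-1}(\Sym^2G+1)$.

To prove the proposition, we use the operators
\[
H(z)=\exp\sum_{n\geq1}\frac{p_nz^n}{n},\qquad
Y(z)=\exp\sum_{n\geq1}z^n\frac{\partial}{\partial p_n}=\sum_{q\geq0}h_q^\perp z^q.
\]
Note that $Y(z)^{-1}=\sum_p(-z)^pe_p^\perp$.
Bernstein's operators $\sR_a$ are defined by
\[
\sum_{a\in\ZZ}\sR_az^a=H(z)Y(z^{-1})^{-1}.
\]
They satisfy $\sR_as_\nu=s_{(a,\nu)}$, where the right hand side is the Jacobi--Trudi determinant~\cite[I.5, Example 29]{Mac}.
This determinant equals $(-1)^\ell s_\lambda$ in case (a) of Lemma \ref{lem:bott}, and it vanishes if $a\geq0$ and there is no such $\ell$.
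So the proof of Proposition \ref{prop:filtration} gives the recursion
\begin{equation}\label{eq:rec}
f_{k+1,j}=\sum_{q\geq0}\sR_{2j-q}h_q^\perp f_{k,j}-h_{2j-2}^\perp f_{k,j-1}\qquad(j\geq1).
\end{equation}

\begin{lemma}\label{lem:conj}
For every integer $w$, we have
\[
\Bigl(\sum_{q\geq0}\sR_{w-q}h_q^\perp\Bigr)e^\Delta=e^\Delta\,\Phi_w,\qquad
\Phi_w=\sum_{p\geq0}(-1)^p(\sR_{w-p}-\sR_{w-p-2})e_p^\perp.
\]
\end{lemma}
\begin{proof}
From $e^{-\Delta}p_ne^{\Delta}=p_n-2n\,\partial/\partial p_n$ and the Baker--Campbell--Hausdorff formula, we get
\[
e^{-\Delta}H(z)e^\Delta=(1-z^2)H(z)Y(z)^{-2}.
\]
Since $Y$ commutes with $\Delta$, it follows that
\[
H(z)Y(z^{-1})^{-1}Y(z)\,e^\Delta=e^\Delta\,(1-z^2)H(z)Y(z^{-1})^{-1}Y(z)^{-1}.
\]
The lemma is the coefficient of $z^w$.
\end{proof}

\begin{lemma}\label{lem:rect}
For $w\geq2$ and $r\geq0$, we have $\Phi_ws_{(w^r)}=s_{(w^{r+1})}-s_{((w-2)^{r+1})}$.
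\end{lemma}
\begin{proof}
We have $e_p^\perp s_{(w^r)}=s_{(w^{r-p},(w-1)^p)}$ for $0\leq p\leq r$, and zero for $p>r$.
Subtract $(0,1,\dots,r)$ from the sequence $(a,w^{r-p},(w-1)^p)$.
The result is $a$, followed by the integers from $w-1$ down to $w-r-1$ with $w-r+p-1$ omitted.
The Jacobi--Trudi determinant vanishes if $a$ repeats one of them.

For $a=w-p$, the surviving terms are $p=0$ and $p=(r+1)/2$.
They contribute $s_{(w^{r+1})}$ and $(-1)^rs_{((w-1)^{r+1})}$.
For $a=w-p-2$, the surviving terms are $p=r$ and $p=(r-1)/2$.
They contribute $-s_{((w-2)^{r+1})}$ and $-(-1)^rs_{((w-1)^{r+1})}$.
The terms with $p=(r\pm1)/2$ occur only for odd $r$, and then they cancel.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:class}]
The cases $k=0$ and $j=0$ are trivial.
Assume the formula for $k$.
Let $w=2j$ with $2\leq w\leq k+2$, and put $r=k+1-w\geq-1$.
By \eqref{eq:rec} and Lemma \ref{lem:conj},
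\[
f_{k+1,j}=(-1)^je^\Delta\bigl(\Phi_ws_{(w^r)}+h_{w-2}^\perp s_{((w-2)^{r+2})}\bigr),
\]
where the first term is absent if $r=-1$.
The second term in the bracket is $s_{((w-2)^{r+1})}$.
So the bracket equals $s_{(w^{r+1})}$, by Lemma \ref{lem:rect} if $r\geq0$, and trivially if $r=-1$.
\end{proof}

\section{Cohomology of $\Theta^l\otimes\Sch_\mu(G)$}\label{sec:cohomology}

We return to the moduli stack.
For a point $x\in C$, let $\fP\to\fM$ be the $\PP^1$-bundle of pairs $E'\subset E$ such that $E/E'$ has length one and is supported at $x$.
Let $Q$ be the line bundle on $\fP$ with fiber $E/E'$.

\subsection{Hecke reflections}

\begin{lemma}\label{lem:bwb}
Let $x_1,\dots,x_e$ be distinct points, let $a_1,\dots,a_e\geq0$, and put $\cA=\Theta^l\otimes\bigotimes_u\Sym^{a_u}\cE_{x_u}$.
\begin{enumerate}
\item If $l\geq0$, then $H^i(\fM,\cA)=0$ for $i>\sum_u\lfloor a_u/(l+2)\rfloor$.
\item If $l=-1$ or $l=-2$, then $H^i(\fM,\cA)=0$ for all $i$.
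\end{enumerate}
\end{lemma}
\begin{proof}
When $0\leq a_u\leq l$ for all $u$, the vanishing of the higher cohomology is Teleman's theorem~\cite{Tel1} (see also \cite{Tel2}).
We deduce the rest by the reflection argument of \cite[\S3]{TW}.
We may assume $e\geq1$.
Take $x=x_1$, let $\cA'$ be the product of the factors at the other points, and put
\[
\kappa=l+2,\qquad \cH(b)=R\Gamma(\fP,\Theta^l\otimes Q^{b-1}\otimes\cA')\quad(b\in\ZZ).
\]
Then $R\Gamma(\fM,\cA)=\cH(a_1+1)$.

The stack $\fP$ has two $\PP^1$-fibrations, and $\cA'$ is pulled back along both.
If we forget $E'$, then $\Theta$ and $Q$ have degrees $0$ and $1$ on the fibers, and the relative canonical bundle is $Q^{-2}$.
If we forget $E$, they have degrees $1$ and $-1$, and the relative canonical bundle is $Q^2$.
On any $\PP^1$-bundle with relative canonical bundle $\omega$, and for a line bundle $\mathcal L$ of fiber degree $d\geq-1$, the derived direct image of $\mathcal L\otimes\omega^{d+1}$ is that of $\mathcal L$ shifted by $[-1]$.
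Both vanish if $d=-1$.
Therefore $\cH(0)=\cH(\kappa)=0$, and
\[
\cH(-b)\cong\cH(b)[-1]\quad(b\geq0),\qquad
\cH(2\kappa-b)\cong\cH(b)[-1]\quad(b\leq\kappa).
\]
In particular, $\cH(b+2\kappa)\cong\cH(b)[-2]$ for $b\geq0$.

If $\kappa=0$, this forces $\cH(b)=0$, because $\cH(b)$ is bounded below.
If $\kappa\geq1$ and $b\geq0$, then $\cH(b)=0$ when $\kappa$ divides $b$, which proves (2).
Otherwise $\cH(b)\cong\cH(b_0)[-\lfloor(b-1)/\kappa\rfloor]$ for some $1\leq b_0\leq l+1$.
Doing this at each point reduces (1) to Teleman's theorem.
\end{proof}

\subsection{Removing the unstable strata}

Let $\mathbb{G}_m$ act on a split bundle $L\oplus KL^{-1}$ with weight $1$ on $L$ and weight $-1$ on $KL^{-1}$.
We say that a perfect complex on $\fM$ has \textit{width at most $n$} if, at every such bundle, the weights on its derived fiber lie in $[-n,n]$.
For example, $\cE_{x_1}\otimes\dots\otimes\cE_{x_n}$, $F^{\otimes n}$ and $\Sch_\mu(G)$ with $|\mu|=n$ have width at most $n$.
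The weight of $\Theta$ is $-2d$ when $\deg L=g-1+d$.

Let $\fP^{ss}\subset\fP$ be the preimage of $\fMs$, and $\fH\subset\fP^{ss}$ the open substack where $E'$ is stable.
It is a $\mu_2$-gerbe over a smooth projective variety of dimension $3g-2$, namely a $\PP^1$-bundle over the moduli space of stable bundles with determinant $K(-x)$.
Its canonical bundle is $\Theta^{-4}\otimes Q^{-2}$.

\begin{lemma}\label{lem:window}
Let $\cA$ have width at most $2g-3$.
\begin{enumerate}
\item $R\Gamma(\fM,\Theta^l\otimes\cA)\cong R\Gamma(\fMs,\Theta^l\otimes\cA)$ for $l\geq-2$.
\item $R\Gamma(\fMs,\Theta^l\otimes\cA)\cong R\Gamma(\fH,\Theta^l\otimes\cA)$ for all $l$.
\item $H^i(\fMs,\Theta^l\otimes\cA)^\vee\cong H^{3g-3-i}(\fMs,\Theta^{-l-4}\otimes\cA^\vee)$ for all $l$ and $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
We follow the method of \cite{Tel2} and \cite[\S1]{TW}.
Let $\fS_d$ be the stack of extensions $0\to L\to E\to KL^{-1}\to0$ with $\deg L=g-1+d$.
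For $d\geq1$, these are the Harder--Narasimhan strata of $\fM\setminus\fMs$.
The normal bundle $\cN$ has fiber $H^1(KL^{-2})$, of rank $g-1+2d$.

The complement $\fP^{ss}\setminus\fH$ is the preimage of the Harder--Narasimhan stratum on which $E'$ has a line subbundle $L$ of degree $g-1$.
This $L$ is also a subbundle of $E$, and it determines $E'\subset E$.
So the complement is isomorphic to $\fS_0$.
Its normal bundle $\cN$ has fiber $H^1(KL^{-2}(-x))$, of rank $g$.
In all cases $\cN$ has weight $-2$.

Over the Picard stack, $\fS_d$ is the quotient stack $[A^1/A^0]$, where $A^0\to A^1$ represents $R\Gamma(L^2K^{-1})$ and has weight $2$.
The derived direct image to the Picard stack is computed by tensoring with symmetric powers of $(A^1)^\vee$ and exterior powers of $(A^0)^\vee$, which can only lower weights.
Hence a perfect complex on $\fS_d$ has no cohomology if all its weights at split bundles are negative.

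The cohomology of a perfect complex $\mathcal B$ with supports in $\fS_d$ has an exhaustive filtration whose graded pieces are, up to a shift, the cohomologies of
\[
\mathcal B|_{\fS_d}\otimes\det\cN\otimes\Sym^p\cN,\qquad p\geq0.
\]
For $\mathcal B=\Theta^l\otimes\cA$ and $d\geq1$, the weights are at most
\[
-2ld+(2g-3)-2(g-1+2d)=-2(l+2)d-1.
\]
This is negative for $l\geq-2$.
Since the codimension of $\fS_d$ tends to infinity, (1) follows.

For $d=0$, take $\mathcal B=\Theta^l\otimes\cA$ or $\mathcal B=\Theta^l\otimes\cA\otimes Q^{-2}$.
The weights are at most $(2g-3)+2-2g<0$, so $R\Gamma(\fP^{ss},\mathcal B)\cong R\Gamma(\fH,\mathcal B)$.
The direct images of $\OO$ and $Q^{-2}$ on $\fMs$ are $\OO$ and $\OO[-1]$.
This gives (2), and (3) follows from Serre duality on $\fH$.
\end{proof}

\begin{proposition}\label{prop:degrees}
Let $|\mu|\leq2g-3$.
Then $H^i(\fMs,\Theta^l\otimes\Sch_\mu(G))=0$ in each of the following cases:
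\begin{enumerate}
\item $l\geq0$ and $i>0$;
\item $-3\leq l\leq-1$;
\item $l\leq-4$ and $i<3g-3-|\mu|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $n=|\mu|$.
The complex $\Sch_\mu(G)$ is a direct summand of $F^{\otimes n}[n]$, and its dual is a direct summand of $F^{\otimes n}$.
By Lemma \ref{lem:window} (3), it suffices to show that $H^i(\fMs,\Theta^l\otimes F^{\otimes n})$ vanishes for $i>n$ if $l\geq0$, and for all $i$ if $l=-1,-2$.

Let $\mathcal C$ be the derived direct image of $\Theta^l\otimes\cE^{\boxtimes n}$ along $C^n\times\fMs\to C^n$.
It is a perfect complex, and $R\Gamma(\fMs,\Theta^l\otimes F^{\otimes n})=R\Gamma(C^n,\mathcal C)$.
By Lemma \ref{lem:window} (1), its derived fiber at $(x_1,\dots,x_n)$ is
\[
R\Gamma(\fM,\Theta^l\otimes\cE_{x_1}\otimes\dots\otimes\cE_{x_n}).
\]
For $l=-1,-2$, all fibers vanish by Lemma \ref{lem:bwb}, so $\mathcal C=0$.

Let $l\geq0$.
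A point that occurs $b\geq1$ times contributes summands $\Sym^a\cE_x$ with $a\leq b$, and $\lfloor a/(l+2)\rfloor\leq b-1$.
So if there are $e$ distinct points among the $x_u$, the fiber has no cohomology above degree $n-e$.
By Nakayama's lemma, the $i$-th cohomology sheaf of $\mathcal C$ is supported on the locus $e\leq n-i$, which has dimension at most $n-i$.
Thus $R\Gamma(C^n,\mathcal C)$ has no cohomology above degree $n$.
\end{proof}

\subsection{Euler characteristics}

Write $\cE=\cE_0\otimes K^{1/2}$.
Let $\psi^n$ be the Adams operations, and put
\[
\xi_n=R\pr_*(\psi^n\cE_0\otimes K^{1/2}).
\]
We use the following case of the index formula.\footnote{We read the general theorem with the convention of \cite[\S1.2]{TW}, in which the level of $\Theta$ is the form $-\mathrm{Tr}$. The $SL_2$ example printed after that theorem is written with the opposite sign of the deformation parameter. The examples in Section \ref{sec:examples} are sensitive to this sign and confirm it.}

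\begin{theorem}[{Teleman--Woodward~\cite[Theorem 2.15]{TW}}]\label{thm:TW}
Let $l\geq0$.
As formal series in $u_1,u_2,\dots$, we have
\[
\chi\Bigl(\fM,\Theta^l\otimes\exp\sum_nu_n\xi_n\Bigr)
=\sum_t\left(\frac{2l+4-\sum_nn^2u_n(t^n+t^{-n})}{2-t^2-t^{-2}}\right)^{g-1}.
\]
Here $t$ runs over the solutions of $t^{2l+4}=\exp\sum_nnu_n(t^n-t^{-n})$ with constant terms $e^{\pi i\nu/(l+2)}$, $1\leq\nu\leq l+1$.
\end{theorem}

Define a linear form $I_l$ on $\Lambda$ by
\[
I_l(p_{n_1}\cdots p_{n_e})=\chi\Bigl(\fM,\Theta^l\otimes\prod_{u=1}^e\frac{-\xi_{n_u}}{n_u}\Bigr).
\]

\begin{proposition}\label{prop:index}
Let $l\geq0$.
\begin{enumerate}
\item If $|\mu|$ is even and at most $2g-3$, then $\chi(\fMs,\Theta^l\otimes\Sch_\mu(G))=I_l(s_\mu)$.
\item $I_l(e^\Delta s_{(w^r)})=N_g(l;w,r)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The class $\xi_n$ is a combination of complexes of width at most $n$.
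By Lemma \ref{lem:window}, both sides can therefore be computed on $\fH$.
As $|\mu|$ is even, the classes involved descend to the coarse space of $\fH$, where their Euler characteristics depend only on their Chern characters.
Grothendieck--Riemann--Roch gives $\ch\xi_n=\pr_*\ch(\psi^n\cE_0)$.
Hence
\[
\ch_i\xi_n=n^{i+1}\ch_iF=-n\ch_i(\psi^nG).
\]
So $-\xi_n/n$ and $p_n(G)=\psi^nG$ have the same Chern character.
This proves (1), since $\Sch_\mu(G)$ has class $s_\mu(G)$.

(2) Consider the Cauchy kernel
\[
\Omega=\sum_\lambda s_\lambda(y)s_\lambda=\exp\sum_n\frac{p_n(y)p_n}{n}.
\]
Substituting $u_n=-p_n(y)/n^2$ in Theorem \ref{thm:TW} turns its equation into \eqref{eq:bethe}, and gives $I_l(\Omega)=V_{g,l}(y)$.
Moreover,
\[
e^\Delta\Omega=\Omega\cdot\exp\sum_n\frac{p_n(y)^2}{n}=\Omega\prod_{a,b}\frac1{1-y_ay_b}.
\]
Thus $\sum_\lambda I_l(e^\Delta s_\lambda)s_\lambda(y)$ is the series \eqref{eq:N}.
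\end{proof}

\section{The Verlinde formula for $B_k$}\label{sec:main}

We can now state and prove the main theorem.
For $m\in\ZZ$, put
\begin{align*}
P(m)&=\sum_{j\leq m}(-1)^jN_g(m-j;\,2j,\,k+1-2j),\\
P^*(m)&=\sum_{j\geq m+4}(-1)^{j+\binom{k+1}{2}}N_g(j-m-4;\,k+1-2j,\,2j),
\end{align*}
where both sums are restricted to integers $j$ with $0\leq j\leq\frac{k+1}{2}$.

\begin{theorem}\label{thm:main}
Let $C$ be a general curve of genus $g\geq4$, and let $k\geq1$ and $m\in\ZZ$.
\begin{enumerate}
\item If $\rho>0$, then
\[
h^i(B_k,\Theta^m)=
\begin{cases}
P(m),& i=0,\\
P^*(m),& i=\rho,\\
0,&\mbox{otherwise}.
\end{cases}
\]
Every section of $\Theta^m$ on $B_k$ extends to $M$.
\item If $\rho=0$, then $B_k$ consists of $P(m)+P^*(m)$ points.
\end{enumerate}
In particular, the Hilbert polynomial of $B_k$ is $P(m)+(-1)^\rho P^*(m)$.
\end{theorem}

\begin{proof}
By \eqref{eq:stack} and Proposition \ref{prop:filtration}, the complex $R\Gamma(B_k,\Theta^m)$ is built from the complexes
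\[
\mathcal K_{j,\mu,c}=R\Gamma(\fMs,\Theta^{m-j}\otimes\Sch_\mu(G))[c],
\]
where $(j,\mu,c)$ is either $(0,\emptyset,0)$ or a member of the list.
We have $|\mu|\leq2g-3$ by \eqref{eq:window}.
So Proposition \ref{prop:degrees} and the bounds \eqref{eq:bounds} divide these complexes into three groups.
\begin{itemize}
\item If $j\leq m$, then $\mathcal K_{j,\mu,c}$ has cohomology only in degrees at most $-c\leq0$.
\item If $m<j<m+4$, then $\mathcal K_{j,\mu,c}=0$.
\item If $j\geq m+4$, then $\mathcal K_{j,\mu,c}$ has cohomology only in degrees at least $3g-3-|\mu|-c\geq\rho$.
\end{itemize}

By Propositions \ref{prop:class} and \ref{prop:index}, the Euler characteristics in the first group add up to
\[
\sum_{j\leq m}I_{m-j}(f_{k,j})=P(m).
\]
For the third group we use Lemma \ref{lem:window} (3).
In $K$-theory $G^\vee=-G$, so the dual of $\Sch_\mu(G)$ has class $s_\mu(-G)=s_{\mu'}(G)$, as $|\mu|$ is even.
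On symmetric functions of even degree, the involution $s_\mu\mapsto s_{\mu'}$ is $p_n\mapsto-p_n$, which commutes with $\Delta$.
Hence the Euler characteristics in the third group add up to
\[
(-1)^{3g-3}\sum_{j\geq m+4}(-1)^jI_{j-m-4}\bigl(e^\Delta s_{((k+1-2j)^{2j})}\bigr)=(-1)^\rho P^*(m).
\]
This gives the Hilbert polynomial.
It also gives (2), because $B_k$ is then finite by Lemma \ref{lem:dim}, and reduced.

Now let $\rho>0$, so that $\rho\geq2$.
No $\mathcal K_{j,\mu,c}$ has cohomology in degrees $0<i<\rho$, and the same holds for every complex built from them.
The long exact sequence of each triangle therefore breaks at degree $1$.
So the Euler characteristics of the parts in degrees $\leq0$ and in degrees $\geq\rho$ are separately additive.
By Lemma \ref{lem:dim}, the cohomology of $B_k$ lies in degrees $0,\dots,\rho$.
This proves the formula in (1).

Finally, the cone of $R\Gamma(M,\Theta^m)\to R\Gamma(B_k,\Theta^m)$ is built from the $\mathcal K_{j,\mu,c}$ with $j\geq1$.
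These have $c\geq1$, so they have no cohomology in degree $0$.
Hence the restriction map on $H^0$ is surjective.
\end{proof}

\begin{remark}
We did not assume that $B_k$ is nonempty, which was known in part of the range $\rho\geq0$~\cite{Tei1,LNP}.
It follows from the case $m=0$ of the proof.
There the cone has no cohomology in negative degrees, so $\CC\to H^0(B_k,\OO)$ is injective.
\end{remark}

\section{Linear spans and geometric genera}\label{sec:examples}

In this section $e_i$ denotes the elementary symmetric polynomial in the variables $y$, and $x=t+t^{-1}$.

\subsection{The linear span of $B_k$}

The sections of $\Theta$ map $M$ to the linear system $|2\theta|\cong\PP^{2^g-1}$ on the Jacobian.
This map sends $E$ to the divisor $D_E=\{\xi\,|\,h^0(E\otimes\xi)>0\}$; see \cite[\S4]{OPP}.

\begin{corollary}\label{cor:span}
If $\rho>0$, the linear span of $B_k$ in $|2\theta|$ has codimension $c_k(g)=N_g(0;2,k-1)$.
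This is a polynomial in $g$ of degree at most $k-1$.
We have $c_1=c_2=1$ and
\[
c_3=\sum_{i=0}^2\binom gi,\qquad
c_4=\sum_{i=0}^3\binom gi,\qquad
c_5=\sum_{i=0}^4\binom gi+\frac{(g-2)(g-3)^2(g-4)}{12}.
\]
\end{corollary}
\begin{proof}
The first statement is Theorem \ref{thm:main} for $m=1$.
For $l=0$ there is one root $t$, so $V_{g,0}=\eta^{g-1}$.
We compute $\eta$ for $r=4$.
Put $\beta(t)=\prod_a(1-y_at)$.
Equation \eqref{eq:bethe} is the vanishing of
\[
t^4\beta(t^{-1})-\beta(t)=(t^2-1)\bigl((1-e_4)(t^2+1)-(e_1-e_3)t\bigr),
\]
so $x=(e_1-e_3)/(1-e_4)$.
The numerator of $\eta$ is $t\frac{d}{dt}\log$ of the left hand side of \eqref{eq:bethe}.
This gives $\eta=-(1-e_4)t^2/\beta(t)$.
At the root we have
\[
t^{-2}\beta(t)=t^2\beta(t^{-1})=\tfrac12\bigl((1+e_4)(x^2-2)-(e_1+e_3)x+2e_2\bigr).
\]
Substituting the value of $x$, we obtain
\[
\eta=\frac{(1-e_4)^3}{(e_1-e_3)(e_3-e_1e_4)+(1-e_2+e_4)(1-e_4)^2}
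=\frac{(1-e_4)^3}{\prod_{a<b}(1-y_ay_b)}.
\]
In particular, in any number of variables, $\eta-1$ has no terms of degree less than $2$.
This gives the statement on the degree of $c_k$.

For $k\leq5$, the number $c_k$ is the coefficient of $s_{(2^{k-1})}$ in
\[
(1-e_4)^{3g-3}\prod_{a}(1-y_a^2)^{-1}\prod_{a<b}(1-y_ay_b)^{-g-1}.
\]
In the middle factor, the terms with at most two columns are $1+s_{(2)}-s_{(1,1)}+s_{(2,2)}$.
Put $n=g+1$ and $n_2=\binom{n+1}{2}$.
The last factor is the character of $\Sym(\Lambda^2\CC^4\otimes\CC^n)$, and the coefficients of $s_\lambda$ that we need are
\[
\begin{array}{c|cccccccc}
\lambda&(2)&(1,1)&(2,2)&(2,1,1)&(1^4)&(2^3)&(2,2,1,1)&(2^4)\\ \hline
&0&n&n_2&\binom n2&n_2&\binom n3&nn_2&\binom{n_2+1}{2}
\end{array}
\]
The coefficient of a rectangle in a product is obtained by pairing complementary shapes.
We get $c_1=c_2=1$, $c_3=n_2-n+1$, $c_4=\binom n3+n_2-\binom n2$, and
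\[
c_5=\tbinom{n_2+1}{2}+\tbinom n3-nn_2+n_2-(3g-3)(n_2-n)+\tbinom{3g-3}{2}.
\]
These are the stated polynomials.
\end{proof}

Two of these spans are familiar.
Let $\PP\Gamma_{00}\subset|2\theta|$ consist of the divisors with multiplicity at least $4$ at the origin, and $\PP\Gamma_{11}$ of those singular along the surface $C-C$.
The first has codimension $1+\binom{g+1}{2}$~\cite[\S4]{OPP}, and Pauly--Previato~\cite{PP} proved $\Gamma_{00}/\Gamma_{11}\cong\Lambda^3H^0(K)$.

\begin{corollary}
On a general curve, $B_3$ spans $\PP\Gamma_{00}$ for $g\geq4$, and $B_4$ spans $\PP\Gamma_{11}$ for $g\geq5$.
\end{corollary}
\begin{proof}
The multiplicity of $D_E$ at $\xi$ is at least $h^0(E\otimes\xi)$, and it is even at the origin.
Also $h^0(E(p-q))\geq h^0(E)-2$ for $p,q\in C$.
So the images of $B_3$ and $B_4$ lie in the two subspaces.
The codimensions agree by Corollary \ref{cor:span}.
\end{proof}

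\begin{example}
For $(g,k)=(4,3)$, $(5,4)$ and $(7,5)$, we get $h^0(B_k,\Theta)=5$, $6$ and $9$.
These are the values for the cubic threefold in $\PP^4$, the Veronese surface in $\PP^5$, and the Fano threefold of degree $12$ in $\PP^8$.

For $l=1$ and $r=2$, equation \eqref{eq:bethe} becomes $(x-y_1)(x-y_2)=1$, and $\eta=(2x-e_1)/(x-e_1)$.
The sum and the product of the two values of $\eta$ both equal $A=4+e_1^2/(1-e_2)$.
For $g=4$ this gives $V_{4,1}=A^3-3A^2$ and $N_4(1;2,2)=122$.
Hence $h^0(B_3,\Theta^2)=136-122+1=15$, the dimension of the space of quadrics on $\PP^4$.
\end{example}

\subsection{The top cohomology}

For $\rho>0$, Theorem \ref{thm:main} gives the geometric genus $h^\rho(B_k,\OO)=P^*(0)$.
It is $0$ for $k\leq6$ and $1$ for $k=7$.
The next case follows from a closed form that holds for all even $k$.

\begin{corollary}\label{cor:top}
Let $k=2a$.
Then $P^*(m)=0$ for $m>a-4$, and $P^*(a-4)$ is the coefficient of $u^a$ in
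\[
\frac{(1+u)^g(1-u)^{2a+1}}{1-3u+u^2}.
\]
In particular, for $g\geq14$ the geometric genus of $B_8$ is
\[
\binom g4-6\binom g3+17\binom g2-27g+28.
\]
\end{corollary}
\begin{proof}
We have $P^*(a-4)=N_g(0;1,2a)$.
The involution $p_n(y)\mapsto-p_n(y)$ exchanges $s_{(1^{2a})}$ and $s_{(2a)}$, and fixes the product in \eqref{eq:N}.
So we need the coefficient of $y^{2a}$ in $\eta^{g-1}/(1-y^2)$ for one variable $y$, where now
\[
t^4\,\frac{1-yt}{1-y/t}=1,\qquad
(4-x^2)\,\eta=4-\frac{xy-2y^2}{1-xy+y^2}.
\]
The first equation is $x=y(x^2-1)$, and then the second gives $\eta=1+x^2$.
Put $u=x^2$, so that $y^2=u/(1-u)^2$.
The desired coefficient is
\[
\operatorname{Res}_{u=0}\frac{(1+u)^{g-1}}{1-y^2}\,\frac{d(y^2)}{y^{2a+2}}
=\operatorname{Res}_{u=0}\frac{(1+u)^g(1-u)^{2a+1}}{1-3u+u^2}\,\frac{du}{u^{a+1}}.
\]
For $a=4$, use $(1-u)^9/(1-3u+u^2)=1-6u+17u^2-27u^3+28u^4+\cdots$.
\end{proof}

\begin{example}
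For $(g,k)=(13,8)$ we have $\rho=0$, $P(0)=1$ and $P^*(0)=2$.
So $B_8$ consists of three points, in agreement with Farkas--Jensen--Payne~\cite{FJP}.
In genus $14$, the locus $B_8$ is a threefold of geometric genus $14$.
\end{example}

\end{document}
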